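# The filling threshold for closed geodesics in large genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** Wu and Xue asked whether, on a Weil–Petersson random hyperbolic surface of genus $g$, most closed geodesics of length much greater than $g$ are filling. We prove that they are, and we determine the whole transition. At length $2\pi^2tg$, the expected proportion of filling geodesics tends to $0$ if $t\le1$ and to $\sqrt{1-t^{-2}}$ if $t>1$. For arbitrary surfaces with spectral gap and systole bounded below, we show that most geodesics fill beyond length $g\log g$, which is optimal. We also prove the conjecture of Dozier and Sapir that most are non-simple beyond length $\sqrt g$.

## 1. Introduction

Let $X$ be a closed oriented hyperbolic surface of genus $g$, and let $\mathcal S(X)$ be its set of unoriented simple closed geodesics. Closed geodesics are taken to be primitive. A closed geodesic *fills* if its complement is a union of discs, or equivalently if it meets every member of $\mathcal S(X)$. Among the closed geodesics of length at most $L$, let $F(X,L)$ be the proportion that fill and $S(X,L)$ the proportion that are simple. Both are $0$ if there are no such geodesics.

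### Previous results

By the isoperimetric inequality, $F(X,L)=0$ for $L<2\pi(g-1)$. Wu and Xue [WX] asked the following question (see also [H, Question 1.12]).

> As $g\to\infty$, on a generic surface for the Weil–Petersson measure, are most closed geodesics of length significantly greater than $g$ filling?

The best previous result is due to Dozier and Sapir [DS, Theorems 1.1 and 1.4]. Fix $\lambda>0$ and $0<\ell_0\le1$. Let $\mathcal X_g$ be the set of genus $g$ surfaces with first Laplace eigenvalue $\lambda_1\ge\lambda$ and systole at least $\ell_0$. They proved that for each $\epsilon>0$ there is $C_\epsilon$ such that, for all $X\in\mathcal X_g$,

$$F(X,L)\ge1-\epsilon\ \text{ if } L\ge C_\epsilon\, g(\log g)^2,\qquad S(X,L)\le\epsilon\ \text{ if } L\ge C_\epsilon\sqrt g\log g. \tag{1}$$

They suggested that $g\log g$ might be the optimal filling scale on $\mathcal X_g$ [DS, Remark 1.5]. They also conjectured that $\sqrt g$ suffices in the second statement [DS, Conjecture 1.2]. The analogue of that conjecture for Weil–Petersson random surfaces is proved in [WX].

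Gao, Wang and Wu [GWW] showed that, with probability tending to one, a Weil–Petersson random surface has a filling multi-geodesic of length at most $(300+\epsilon)g$. Basmajian and Parlier [BP, Theorem 1.3] bounded the number of non-filling geodesics by $Ae^{aL}$, where $A$ and $a<1$ depend on the genus and on a lower bound for the systole.

### New results

Let $\Pi$ be the Poisson process on $(0,\infty)$ with intensity $\frac{\cosh x-1}{x}dx$. For $t\in[0,\infty]$ put
$$Z(t)=\prod_{x\in\Pi}(1-e^{-tx}).$$

**Theorem A.** *Let $X$ be a Weil–Petersson random surface of genus $g\to\infty$, and suppose $L/(2\pi^2g)\to t\in[0,\infty]$. Then*
$$F(X,L)-\prod_{\alpha\in\mathcal S(X)}\bigl(1-e^{-t\ell(\alpha)}\bigr)\longrightarrow0\quad\text{in probability},$$
*and $F(X,L)\to Z(t)$ in distribution. Almost surely, $Z(t)=0$ for $t\le1$, $0<Z(t)<1$ for $1<t<\infty$, and $Z(\infty)=1$. For $t\ge1$,*
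$$\lim_{g\to\infty}\mathbb E\,F(X,L)=\sqrt{1-t^{-2}}.$$

Thus $F(X,L)\to1$ in probability if and only if $L/g\to\infty$, which answers the question of Wu and Xue. Also, with probability tending to one, some single closed geodesic of length at most $(2\pi^2+\epsilon)g$ fills. This lowers the constant $300$ of [GWW] to $2\pi^2$.

In the next two theorems, $c,C>0$ depend only on $\lambda$ and $\ell_0$, and $o(1)\to0$ as $g\to\infty$ uniformly in $X$ and $L$.

**Theorem B.** *Let $X\in\mathcal X_g$.*

1. *If $L\ge Cg$, then $\displaystyle 1-F(X,L)\le C\sum_{\beta\in\mathcal S(X)}e^{-cL\ell(\beta)/g}+o(1)$.*
2. *For each $\epsilon>0$ there is $C_\epsilon$ such that $F(X,L)\ge1-\epsilon$ whenever $L\ge C_\epsilon\,g\log g$.*
3. *Fix $K$. If $X$ has a pants decomposition with all cuffs of length at most $K$, and $L\le K^{-1}g\log g$, then $F(X,L)=o(1)$.*

Surfaces as in part 3 are obtained by gluing fixed pants along cubic expander graphs (see [DS, Remark 1.3]). So the order $g\log g$ in part 2 is optimal.

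**Theorem C.** *If $X\in\mathcal X_g$ and $L\ge10\sqrt g$, then $S(X,L)\le e^{-cL/\sqrt g}+o(1)$. For each $\epsilon>0$ there is $C_\epsilon$ such that $S(X,L)\le\epsilon$ whenever $L\ge C_\epsilon\sqrt g$.*

The second assertion is [DS, Conjecture 1.2].

### Method

We start from the idea by which Basmajian and Parlier count non-filling geodesics. Such a geodesic lies in the complement of a simple closed geodesic $\alpha$. That complement has an entropy gap, and the resulting exponential saving can be summed over $\alpha$.

On a fixed surface the sum is harmless, because the number of simple geodesics grows polynomially. In large genus it grows like $e^{\ell}$ at the relevant lengths. We therefore need the sharp saving and its dependence on $\alpha$.

We show that avoiding an arc of length $m$ costs essentially $e^{-tm}$, provided the arc stays far from itself. We then stop $\alpha$ at its first close return. This return closes up to another *simple* geodesic, so the stopped arcs can again be counted by a sum over $\mathcal S(X)$. The competition between $e^m$ and $e^{-tm}$ gives the threshold $t=1$.

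To obtain sharp constants, we first couple a uniformly chosen closed geodesic with independent geodesic segments. As in [DS], this rests on Margulis's use of mixing, which we combine with the unfolding from Selberg's trace formula. Results on Poisson line processes [ALSW, BJST] suggested the threshold but are not used.

## 2. Notation and standard facts

Until Section 7, $X=\Gamma\backslash\mathbb H\in\mathcal X_g$ and $g$ is large. Constants, including a small $\kappa\in(0,\frac12)$, depend only on $\lambda$ and $\ell_0$ unless stated otherwise.

Write $G=\mathrm{PSL}_2(\mathbb R)=T^1\mathbb H$ and $M=\Gamma\backslash G=T^1X$, and let $\pi$ denote the base-point map. Give $G$ a left-invariant Riemannian metric for which $\pi$ is $1$-Lipschitz. Haar measure is area times angle, so $M$ has volume $V=8\pi^2(g-1)$. Let $\mu$ be the normalized volume on $M$. Put
$$a_r=\begin{pmatrix}e^{r/2}&0\\0&e^{-r/2}\end{pmatrix},\qquad n_x=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad u_y=\begin{pmatrix}1&0\\y&1\end{pmatrix}.$$
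The geodesic flow is $v\mapsto va_r$. The *arc of length $m$ from $v$* is the path $r\mapsto\pi(va_r)$, $0\le r\le m$.

We use two known results.

**(E1) Mixing** ([R], [Ma, Theorem 2]). For smooth real functions $f_1,f_2$ on $M$ and $r\ge1$,
$$\Bigl|\int f_1(v)f_2(va_r)\,d\mu-\int f_1\,d\mu\int f_2\,d\mu\Bigr|\le Ce^{-\kappa r}\|f_1\|_{C^3}\|f_2\|_{C^3}.$$

**(E2) Prime geodesic theorem.** For $r\ge1$, the number of oriented closed geodesics of length at most $r$ is $\mathrm{Li}(e^r)+O(ge^{(1-\kappa)r})$. This follows from [WX, Theorem 2], since at most $2g-2$ eigenvalues lie in $[0,\frac14]$ [OR].

We also use three elementary facts.

**(G1)** For $\theta\in(0,\pi/2)$ there is $\varepsilon(\theta)>0$ with the following property. If two unit vectors at one point make an angle in $[\theta,\pi-\theta]$, then the complete geodesics through any $\varepsilon(\theta)$-perturbations of them cross transversally. We call a crossing with angle in $[\theta,\pi-\theta]$ a *$\theta$-crossing*.

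**(G2)** Given a point of $\mathbb H$ and a ball of radius $R$, the directions whose ray is in that ball at time $q\ge0$ have angular measure $O_R(e^{-q})$.

**(G3)** If $A$ is hyperbolic with translation length $\ell(A)$, then
$$\sinh\frac{d(z,Az)}2=\cosh d(z,\operatorname{axis}A)\,\sinh\frac{\ell(A)}2 .$$

## 3. Coupling with independent segments

Suppose $10\sqrt g\le L\le g^2$, and set
$$k=\lfloor L/\sqrt g\rfloor,\qquad T=(\log g)^2,\qquad b=\frac{L-\log g}{k}-T,\qquad\delta=g^{-9}.$$
Then $\frac12\sqrt g\le b\le2\sqrt g$, $kb=(1-o(1))L$, and $kT=o(L)$.

**Proposition 1.** *There is a probability space carrying a closed geodesic $\gamma$ of length in $[L/2,L]$ and vectors $v_1,\dots,v_k\in M$ with the following properties. Call the arc of length $b$ from $v_i$ the $i$-th segment.*

*(a) The law of $\gamma$ is within $o(1)$ in total variation of the uniform law on closed geodesics of length at most $L$. The law of $(v_1,\dots,v_k)$ is within $o(1)$ in total variation of $\mu^{k}$.*

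*(b) Every tangent vector of every segment is within $\delta$ of a tangent vector of $\gamma$.*

*(c) There is a union $J$ of $k$ subarcs of $\gamma$, each of length at most $3T$, outside which $\gamma$ stays within $\delta$ of the segments. Given $\gamma$, the law of $J$ is invariant under rotation along $\gamma$.*

**Proof.** *Step 1: the measure.* Put $\delta_0=g^{-10}$. Choose a smooth probability density $\rho$ on $G$ that is invariant under inversion, is supported within $\delta_0$ of the identity, and has $C^3$ norm $O(\delta_0^{-6})$. Let $\Phi$ be the density of $ha_Th'$, where $h,h'$ are independent with density $\rho$.

Put $\rho_x(z)=V\sum_{A\in\Gamma}\rho(x^{-1}Az)$. By (E1), uniformly in $x,y\in G$,
$$V\sum_{A\in\Gamma}\Phi(x^{-1}Ay)=\int_M\rho_x(z)\rho_y(za_T)\,d\mu(z)=1+O(g^{-10}). \tag{2}$$

Let $\psi(\tau)=e^\tau/(g-1)$, a probability density on $[0,\log g]$. Put $b_1=b+\tau$ and $b_i=b$ for $i>1$. Let $\mathcal F\subset G$ be a fundamental domain for $\Gamma$. On $[0,\log g]\times\mathcal F^k\times\Gamma^k$ consider the measure
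$$d\nu=\psi(\tau)\prod_{i=1}^k\Phi\bigl(a_{-b_i}x_i^{-1}A_ix_{i+1}\bigr)\,d\tau\,dx_1\cdots dx_k,\qquad x_{k+1}=x_1 .$$
Set $v_i=\Gamma x_i$. Sum over the $A_i$ and apply (2). Since $k\le g^{3/2}$, the $(v_i)$-marginal of $\nu$ has density $1+o(1)$ with respect to $\mu^k$. In particular $\nu$ has mass $1+o(1)$.

Now change variables to
$$y_i=A_1\cdots A_{i-1}x_i,\qquad A=A_1\cdots A_k,\qquad y_{k+1}=Ay_1 .$$
Then $y_1\in\mathcal F$, while $y_2,\dots,y_k\in G$ and $A\in\Gamma$ are unconstrained. The density becomes
$$\psi(\tau)\prod_{i=1}^k\Phi(a_{-b_i}y_i^{-1}y_{i+1}). \tag{3}$$
On its support, $y_i^{-1}y_{i+1}=a_{b_i}h_ia_Th_i'$ with $h_i,h_i'$ within $\delta_0$ of the identity.

*Step 2: shadowing.* For small $\eta$, let $P_\eta=\{u_ya_rn_x:|x|,|y|\le\eta,\ r\ge2\}$. This set is preserved by multiplication on either side by $a_r$ with $r\ge0$. With $q=1+xy'$, we have
$$u_ya_rn_x\cdot u_{y'}a_{r'}n_{x'}=u_{y+e^{-r}y'/q}\;a_{r+r'+2\log q}\;n_{x'+e^{-r'}x/q}.$$
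Hence $h_ia_Th_i'\in P_\eta$ for some $\eta=O(\delta_0)$, with middle coordinate $T+O(\delta_0)$. By induction, the same identity shows that a product of $j$ elements of $P_\eta$ lies in $P_{2\eta}$, and that middle coordinates add up to an error $O(j\eta^2)$.

The fixed points of $u_ya_rn_x\in P_{2\eta}$ solve $y\xi^2-(1-xy-e^{-r})\xi-x=0$. One of them is $O(\eta)$, and the reciprocal of the other is $O(\eta)$. So this element is hyperbolic, and its axis has a tangent vector within $O(\eta)$ of the identity.

Let $w=y_ia_r$ with $0\le r\le b$. Then $w^{-1}Aw$ is a cyclic product of the $k$ elements $h_ja_Th_j'$, interspersed with diagonal elements of nonnegative time. It therefore lies in $P_{2\eta}$. So $A$ is hyperbolic, and $w$ is within $\delta$ of a tangent vector of its axis. Taking $\gamma$ to be the projection of that axis gives (b).

Join $\pi(y_ia_b)$ to $\pi(y_{i+1})$ by a geodesic arc, which has length at most $3T$. These connecting arcs, the lifted segments, and all their translates by powers of $A$ form a continuous $A$-invariant path. Orthogonal projection to the axis is $1$-Lipschitz and maps this path onto the axis. Let $J$ be the image of the connecting arcs. This gives the first assertion of (c).

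*Step 3: the weight of a geodesic.* The density (3) is invariant under the action $((y_i),A)\mapsto((A'y_i),A'AA'^{-1})$ of $A'\in\Gamma$. Hence the part of $\nu$ on which $A$ is conjugate to a given $A_0$ unfolds to $[0,\log g]\times\Gamma_{A_0}\backslash G^k$, with $A=A_0$. Here $\Gamma_{A_0}$ is the centralizer of $A_0$ in $\Gamma$. Translations along the axis of $A_0$ preserve this measure, which gives the rotation invariance in (c).

Let $f\in C_c(G)$ be the density of
$$\Theta=a_\tau\Theta_0,\qquad\Theta_0=\prod_{i=1}^ka_bh_ia_Th_i',$$
where $\tau,h_i,h_i'$ are independent with densities $\psi,\rho,\rho$. Integrate out $\tau,y_2,\dots,y_k$. The conjugacy class of $A_0$ then has mass
$$\int_{\Gamma_{A_0}\backslash G}f(y^{-1}A_0y)\,dy=\ell_{\rm prim}(A_0)\,W(\ell(A_0)),\qquad W(\ell)=\int_{\{a_r\}\backslash G}f(y^{-1}a_\ell y)\,dy,$$
where $\ell_{\rm prim}$ is the length of the primitive root. The function $W$ is continuous on $(0,\infty)$. By the Weyl integration formula, $\ell(\Theta)$ has probability density $c_*\sinh^2(\ell/2)W(\ell)$, where $c_*>0$ is an absolute constant.

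We compute this density directly. By Step 2, $\Theta_0=u_ya_rn_x$ with $x,y=O(\delta_0)$ and $r=L-\log g+O(k\delta_0)$. Taking traces,
$$2\cosh\frac{\ell(\Theta)}2=e^{(r+\tau)/2}\bigl(1+(xy+e^{-r})e^{-\tau}\bigr).$$
Thus $\ell(\Theta)=r+\tau+O(\delta_0)$ and $\partial_\tau\ell(\Theta)=1+O(\delta_0)$. Given $\Theta_0$, the density of $\ell(\Theta)$ is therefore $(1+o(1))e^{\ell-L}$ on an interval whose endpoints are within $1/g$ of $L-\log g$ and $L$. It vanishes elsewhere.

Define
$$I^-=[L-\log g+\tfrac1g,\ L-\tfrac1g],\qquad I^+=[L-\log g-\tfrac1g,\ L+\tfrac1g].$$
Averaging over $\Theta_0$, we find that each primitive class with length in $I^-$ has mass $(4/c_*+o(1))Le^{-L}$. Every class has mass $O(Le^{-L})$, and classes with length outside $I^+$ have mass zero.

By (E2), there are $(1+o(1))e^L/L$ primitive classes with length in $I^-$. There are $o(e^L/L)$ other classes of length at most $L+1/g$, including the non-primitive ones. So the event that $A$ is primitive with $\ell(A)\in I^-$ carries all but $o(1)$ of the mass. Normalizing $\nu$ on this event proves (a) and preserves (b) and (c). ∎

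By (a), we may compute with independent $\mu$-distributed vectors $v_i$ at the cost of a single additive error $o(1)$. All union bounds below are taken in this independent model.

## 4. The cost of avoiding an arc

**Lemma 2.** *Let $\omega$ be a measure on $X$ of mass $|\omega|$ whose lift $\tilde\omega$ to $\mathbb H$ gives mass $O(1)$ to every unit ball. Then for $r\ge0$,*
$$\int_X\tilde\omega(B(\tilde z,r))\,d\omega(z)\le C\Bigl(\frac{|\omega|^2e^r}{g}+|\omega|e^{(1-\kappa)r}\Bigr).$$

**Proof.** Put $f(z)=\tilde\omega(B(\tilde z,1))$. Both $\int f$ and $\int f^2$, taken with respect to area, are $O(|\omega|)$. Let $\mathcal A_R$ be the operator that integrates the lift of a function over balls of radius $R$. By the triangle inequality, the left side of the lemma is at most $C\langle f,\mathcal A_{r+2}f\rangle$.

On constants, $\mathcal A_R$ has eigenvalue $O(e^R)$. On a Laplace eigenfunction of eigenvalue $\frac14+\xi^2$, its eigenvalue is the Selberg transform
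$$4\sqrt2\int_0^R\cos(\xi u)\sqrt{\cosh R-\cosh u}\,du .$$
For nonconstant eigenfunctions $|\operatorname{Im}\xi|\le\frac12-\kappa$, so this is $O(e^{(1-\kappa)R})$. The lemma follows by splitting $f$ into its constant and mean-zero parts. ∎

Let $\sigma$ be a finite union of geodesic arcs and closed geodesics, of total length $|\sigma|$. Its lifts are segments and complete lines in $\mathbb H$. Call $\sigma$ *$D$-separated* if distinct lifts are at distance at least $D$. Since every nontrivial element of $\Gamma$ moves every point by at least $\ell_0$, every arc of length $\ell_0/2$ is $\ell_0/2$-separated.

**Lemma 3.** *Let $\sigma$ be $D$-separated with $D\ge\ell_0/2$, and put $p=\dfrac{b|\sigma|}{2\pi^2(g-1)}$. Consider the arc of length $b$ from a $\mu$-random vector.*

*(a) It has a $\theta$-crossing with $\sigma$ with probability at least*
$$\frac{p\cos^2\theta}{1+C_0(p+e^{-\kappa D})},$$
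*where $C_0$ depends only on $\lambda$ and $\ell_0$.*

*(b) If $\sigma$ consists of closed geodesics, the arc comes within $\delta$ of $\sigma$ with probability at most $(1+o(1))p$.*

**Proof.** (a) Parametrize vectors by a crossing point $z\in\sigma$, a crossing angle $\phi$ and a flow time $r$. In these coordinates the volume is $|\sin\phi|\,dz\,d\phi\,dr$. So the number $N$ of $\theta$-crossings satisfies
$$\mathbb EN=\frac{4b|\sigma|\cos\theta}{V}=p\cos\theta .$$

Count pairs of crossings by their earlier member. The later one lies on a different lift, at a distance between $D$ and $b$. A length element $dz'$ at distance $d$ subtends an angle of at most $dz'/\sinh d$. Writing $\tilde\sigma$ for the full preimage of $\sigma$, we get
$$\mathbb E\,N(N-1)\le\frac{2b}{V}\int_\sigma\int_{\substack{z'\in\tilde\sigma\\ D\le d(\tilde z,z')\le b}}\frac{dz'\,dz}{\sinh d(\tilde z,z')}.$$
Only $O(1)$ lifts meet a unit ball, so Lemma 2 applies to arclength on $\sigma$. Splitting the distance into unit intervals bounds the right side by
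$$\frac{Cb}{V}\sum_{\lfloor D\rfloor\le j\le b}\Bigl(\frac{|\sigma|^2}g+|\sigma|e^{-\kappa j}\Bigr)\le C_0\,p\,(p+e^{-\kappa D}).$$
Now use $\mathbb P(N\ge1)\ge(\mathbb EN)^2/\mathbb EN^2$.

(b) The arc starts in the $\delta$-neighbourhood of $\sigma$ with probability $O(\delta|\sigma|/g)=o(p)$. The boundary of this neighbourhood has length $2|\sigma|\cosh\delta$. By the same volume formula, the expected number of entries is $p\cosh\delta$. ∎

## 5. Summing over simple closed geodesics

The next lemma shows that the first close return of an arc is governed by a simple geodesic.

**Lemma 4.** *Suppose the least distance between distinct lifts of a geodesic arc $\sigma$ is exactly $D>0$. Let $z_r$, $0\le r\le|\sigma|$, parametrize a lift $\tilde\sigma$ by arclength. Then there are $r\le r'$ and $A\in\Gamma$ such that $d(Az_r,z_{r'})=D$ and $A$ represents a simple closed geodesic of length at most $|\sigma|+D$.*

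**Proof.** Choose $A\ne1$ and $r,r'$ realizing the distance $D$. Replacing $A$ by $A^{-1}$ if necessary, assume $r\le r'$. Let $\zeta:[0,D]\to\mathbb H$ be the geodesic from $z_{r'}$ to $Az_r$.

The interior of $\zeta$ meets no lift of $\sigma$. Indeed, such a lift would be at distance less than $D$ from both $\tilde\sigma$ and $A\tilde\sigma$, and it differs from at least one of them.

The interior of $\zeta$ also projects injectively. Suppose $\zeta(u)=A'\zeta(u')$ with $A'\neq1$ and $0<u,u'<D$. This gives a path of length $u+u'$ from $\tilde\sigma$ to $A'\tilde\sigma$, and a path of length $2D-u-u'$ from $A\tilde\sigma$ to $A'A\tilde\sigma$. Both lengths are at least $D$, so both equal $D$ and both paths are geodesic. Then $A'$ preserves the line containing $\zeta$ and reverses its direction. So $A'$ has a fixed point in $\mathbb H$, which is impossible.

Hence $[z_r,z_{r'}]$ followed by $\zeta$ projects to a simple closed curve. It represents $A$ and has length at most $|\sigma|+D$. ∎

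**Proposition 5.** *Fix $D\ge\ell_0/2$ and $\theta\in(0,\pi/2)$. Suppose $g\le L\le g^2$ and $m_0\ge\ell_0/2$. Put $h=\ell_0/8$ and*
$$s=\frac{L}{2\pi^2g}\cdot\frac{\cos^3\theta}{1+C_0e^{-\kappa D}}.$$
*The probability that $\gamma$ is disjoint from some closed geodesic containing a $D$-separated arc of length $m_0$ is at most*
$$o(1)+Cge^{-(s-1)T}+C\sum_{\beta\in\mathcal S(X)}\ell(\beta)e^{-\ell(\beta)}\!\!\!\sum_{\substack{m\in h\mathbb N\\ m\ge\max(m_0,\,\ell(\beta)-D)-h}}\!\!\!(m+1)e^{-(s-1)m}. \tag{4}$$
*Here $C$ and $o(1)$ may depend on $D$ and $\theta$, but not on $m_0$ or $L$.*

**Proof.** *Step 1: families of arcs.* Let $E_*$ be the set of $v\in M$ whose arc of length $T$ is $D$-separated. For $\beta\in\mathcal S(X)$ and $m\in h\mathbb N$ with $m\le T$, let $E(\beta,m)$ be the set of $v\in M$ satisfying two conditions:

- the arc of length $m$ from $v$ is $D$-separated;
- there are a lift $\tilde v$, an element $A\in\Gamma$ representing $\beta$ with either orientation, and $0\le r\le r'\le m+h$ such that $d(A\pi(\tilde va_r),\pi(\tilde va_{r'}))\le D$.

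Suppose $v$ is tangent to a closed geodesic $\alpha$, and its arc of length $m_0$ is $D$-separated. The least distance between distinct lifts is a continuous, nonincreasing function of the length of the arc. So either $v\in E_*$, or this distance equals $D$ at some length $m'\in[m_0,T)$. In the second case, round $m'$ down to $m\in h\mathbb N$. Lemma 4 then gives $v\in E(\beta,m)$ for some pair with
$$m\ge\max(m_0,\ell(\beta)-D)-h. \tag{5}$$

*Step 2: nets.* Fix $\varepsilon\le\varepsilon(\theta)$ small compared with $\ell_0$. In $E(\beta,m)$, choose a maximal subset whose points are at least $\varepsilon$ apart in the metric
$$d_m(v,w)=\max_{0\le r\le m}d(va_r,wa_r).$$
Do the same in $E_*$ with $m=T$. Call the corresponding arcs *test arcs*. We claim that their numbers are at most
$$C(m+1)e^m\,\ell(\beta)e^{-\ell(\beta)}\quad\text{and}\quad Cge^T, \tag{6}$$
respectively.

Let $U_m=\{n_xa_ru_y:|x|,|r|\le c\varepsilon,\ |y|\le c\varepsilon e^{-m}\}$ with $c$ small. For $w$ in the net, the orbits starting in $wU_m$ stay at distance less than $\varepsilon/2$ from that of $w$ up to time $m+1$, also after lifting to $G$. Thus the boxes $wU_m$ are disjoint. Each is embedded and has volume at least $e^{-m}/C$. This proves the bound for $E_*$.

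For $E(\beta,m)$, every vector $v$ in one of the boxes has a lift satisfying
$$d(A\pi(\tilde va_j),\pi(\tilde va_{j+q}))\le D+3$$
for some integers $0\le j\le m+1$ and $q\ge0$. By changing the lift, we may take $A$ to be one of two fixed representatives of $\beta$, one for each orientation.

Fix $A,j,q$, and write $\ell=\ell(\beta)$. We bound the volume of the possible vectors $\tilde va_j$ in $\langle A\rangle\backslash G$. The base point $z$ satisfies $d(z,Az)\le q+D+3$. This forces $q\ge\ell-D-3$. By (G3), it also confines $z$ to a region of area at most $C\ell e^{(q-\ell)/2}$. Given $z$, the admissible directions have measure at most $Ce^{-q}$, by (G2). The boxes therefore have total volume at most
$$C(m+1)\sum_{q\ge\ell-D-3}\ell e^{-(q+\ell)/2}\le C(m+1)\ell e^{-\ell}.$$
This proves (6).

*Step 3: the union bound.* Apply Lemma 3(a) to a test arc of length $m\le T$. Here $p=o(1)$ and $kp=(1+o(1))mL/(2\pi^2g)$. So for large $g$, the probability that none of $k$ independent segments has a $\theta$-crossing with this arc is at most $e^{-sm}$.

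Sum this over the test arcs of $E_*$ and of all pairs satisfying (5), using (6). Outside an event of probability at most (4), each of these test arcs has a $\theta$-crossing with a segment.

By Step 1 and the maximality of the nets, every $\alpha$ under consideration follows one of these test arcs within $\varepsilon$ in $M$. By Proposition 1(b), $\gamma$ follows every segment within $\delta$. So $\gamma$ crosses $\alpha$, by (G1). ∎

## 6. Proofs of Theorems B and C

For $L>g^2$, the assertions follow from (1). We therefore assume $L\le g^2$.

**Proof of Theorem B, part 1.** Apply Proposition 5 with $D=m_0=\ell_0/2$ and $\theta=\pi/4$. Every closed geodesic contains a $D$-separated arc of length $m_0$, so (4) bounds $1-F(X,L)$.

Here $s$ is a constant multiple of $L/g$, so $s\ge3$ when $L\ge Cg$. The second term of (4) is then $o(1)$. In the inner sum we have $m\ge\ell(\beta)/4$, and
$$(m+1)e^{-(s-1)m}\le(m+1)e^{-m}e^{-sm/3}.$$
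So the inner sum is at most $Ce^{-s\ell(\beta)/12}$, which proves part 1.

**Part 2.** By (E2), $\sum_\beta e^{-2\ell(\beta)}=O(g)$. Hence, for $u\ge2$,
$$\sum_\beta e^{-u\ell(\beta)}\le Cge^{-(u-2)\ell_0}.$$
Part 1 now gives the assertion for $g\ge g_0(\epsilon)$. For $g<g_0(\epsilon)$ it follows from (1) after enlarging $C_\epsilon$.

**Part 3.** We may assume $L\ge g$, since otherwise $F=0$. Let $Y$ be the number of cuffs at distance more than $\delta$ from all of $k$ independent segments. By Lemma 3(b),
$$\mathbb EY\ge(3g-3)\exp\Bigl(-\frac{KL}{10g}\Bigr)\ge g^{9/10}.$$

By the collar lemma, a path of length $r$ comes within $\delta$ of only $O_K(r+1)$ cuffs. Changing one segment therefore changes $Y$ by $O_K(b)$. The Efron–Stein inequality gives
$$\operatorname{Var}Y=O_K(kb^2)=O_K(g^{3/2}\log g).$$
Hence $Y\ge\frac12g^{9/10}$ with probability $1-o(1)$.

By Proposition 1(c), $\gamma$ can meet a cuff counted by $Y$ only along $J$. But $J$ meets only $O_K(kT)=O_K(\sqrt g\log^3g)$ cuffs. So with probability $1-o(1)$, $\gamma$ misses a cuff. ∎

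**Proof of Theorem C.** We first show that two independent segments have a $\frac\pi4$-crossing with probability at least some constant $c_1>0$.

Put $z_j=\pi(v_1a_j)$ for integers $0\le j\le b-1$. Form a graph on these indices by joining $j\neq j'$ when $d_X(z_j,z_{j'})\le2$. Lemma 2, applied to a point mass, gives
$$\#\{A\in\Gamma:d(z,Az)\le q+2\}\le C\bigl(e^q/g+e^{(1-\kappa)q}\bigr)\qquad(z\in\mathbb H).$$
Together with (G2), this yields
$$\mathbb P\bigl(d_X(z_j,z_{j+q})\le2\bigr)\le C(1/g+e^{-\kappa q}).$$
The expected number of edges is thus $O(b)$. By Markov's inequality and Turán's theorem, with probability at least $\frac12$ the graph has an independent set of size at least $cb$.

Take the subarcs of length $\ell_0/2$ of the first segment that start at the corresponding points. Their union is $\ell_0/2$-separated and has length at least $c\sqrt g$. For this union, $p$ is bounded below by a positive constant. Lemma 3(a), applied to the second segment, proves the claim.

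There are $\lfloor k/2\rfloor$ independent pairs of segments. If any pair has a $\frac\pi4$-crossing, then $\gamma$ crosses itself, by Proposition 1(b) and (G1). Hence
$$S(X,L)\le(1-c_1)^{\lfloor k/2\rfloor}+o(1).$$
This proves the first assertion, and the second for $g\ge g_0(\epsilon)$. For smaller $g$, use (1) and enlarge $C_\epsilon$. ∎

## 7. Proof of Theorem A

We use four known facts about a Weil–Petersson random surface $X$ as $g\to\infty$.

**(W1)** For some $\lambda>0$, $\mathbb P(\lambda_1(X)\ge\lambda)\to1$ [Mi, Theorem 4.8].

**(W2)** The numbers of unoriented primitive closed geodesics with lengths in finitely many disjoint bounded intervals converge jointly in law to the corresponding counts for $\Pi$ [MP, Theorem 4.1].

**(W3)** For fixed $R$, with probability tending to one, all closed geodesics of length at most $R$ are simple and their union is $\frac18\log g$-separated. This follows from the disjoint embedded collars constructed in [MT].

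**(W4)** For measurable $f\ge0$, with an absolute constant $C$,
$$\mathbb E\sum_{\beta\in\mathcal S(X)}f(\ell(\beta))\le C\int_0^\infty f(x)\frac{\sinh^2(x/2)}x\,dx .$$
This is Mirzakhani's integration formula combined with the standard volume bounds
$$V_{g,n}(x_1,\dots,x_n)\le V_{g,n}\prod_i\frac{\sinh(x_i/2)}{x_i/2},\qquad V_{g-1,2}+\sum_{i=1}^{g-1}V_{i,1}V_{g-i,1}\le CV_g .$$
See [Mi] and [WX, Section 2].

By (W4), the probability that the systole is less than $\ell_0$ is $O(\ell_0^2)$. Together with (W1), this lets us restrict to $X\in\mathcal X_g$ and let $\ell_0\to0$ at the end of each step.

**The cases $t=0$ and $t=\infty$.** If $t=0$, then $F=0$ for large $g$ by the isoperimetric inequality. If $t=\infty$, then Theorem B(1) and (W4) give, for every fixed $u>1$,
$$\limsup_{g\to\infty}\mathbb E\bigl[(1-F)\mathbf 1_{\mathcal X_g}\bigr]\le C\int_0^\infty e^{-ux}\frac{\sinh^2(x/2)}x\,dx .$$
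Letting $u\to\infty$ shows that $F\to1$ in probability.

From now on $0<t<\infty$. Let $\mathcal S_R$ be the set of simple closed geodesics of length at most $R$. Let $F_R\ge F$ be the proportion of closed geodesics of length at most $L$ that meet every member of $\mathcal S_R$. Put
$$Q_R=\prod_{\alpha\in\mathcal S_R}(1-e^{-t\ell(\alpha)}),\qquad Z_R=\prod_{x\in\Pi,\ x\le R}(1-e^{-tx}),$$
and let $Q\le Q_R$ be the product over all of $\mathcal S(X)$.

**Step 1: for fixed $R$, $F_R-Q_R\to0$ in probability.** By (W2), $\#\mathcal S_R$ is tight. So we may assume that it is bounded and that the event in (W3) holds. Let $\sigma$ be the union of a nonempty subset of $\mathcal S_R$. In Lemma 3 we then have $p=o(1)$ and $kp=t|\sigma|+o(1)$.

For each fixed $\theta$, apply Lemma 3(a) with $D=\frac18\log g$. With Proposition 1(b) and (G1), it gives
$$\mathbb P(\gamma\cap\sigma=\emptyset)\le e^{-t|\sigma|\cos^2\theta}+o(1).$$

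Conversely, if $\gamma$ meets $\sigma$, select an intersection time depending only on $\gamma$ and $\sigma$. By rotation invariance, it lies in $J$ with probability at most $6kT/L=o(1)$. If it does not lie in $J$, some segment comes within $\delta$ of $\sigma$. So Lemma 3(b) gives
$$\mathbb P(\gamma\cap\sigma=\emptyset)\ge\bigl(1-(1+o(1))p\bigr)^k-o(1)=e^{-t|\sigma|}-o(1).$$

Letting $\theta\to0$, we obtain $\mathbb P(\gamma\cap\sigma=\emptyset)=e^{-t|\sigma|}+o(1)$. Inclusion–exclusion now yields $F_R=Q_R+o(1)$.

**Step 2: the limiting product.** By (W2) and (W3), $Q_R\to Z_R$ in distribution. As $R\to\infty$ we have $Z_R\downarrow Z(t)$. The exponential formula for Poisson processes gives
$$\mathbb EZ_R=\exp\Bigl(-\int_0^Re^{-tx}\,\frac{\cosh x-1}{x}\,dx\Bigr).$$

For $t\le1$, the integral diverges as $R\to\infty$, so $Z(t)=0$ almost surely. Since $F\le F_R$ and $Q\le Q_R$, both $F$ and $Q$ tend to $0$ in probability. This proves the theorem for $t\le1$.

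For $t>1$, differentiating in $t$ shows that the integral over $(0,\infty)$ equals $-\frac12\log(1-t^{-2})$. Hence $\mathbb EZ(t)=\sqrt{1-t^{-2}}$. Moreover, almost surely $\sum_{x\in\Pi}e^{-tx}<\infty$ and $\Pi\neq\emptyset$, so $0<Z(t)<1$.

**Step 3: long simple geodesics are negligible when $t>1$.** By (W4), $\mathbb E(Q_R-Q)\to0$ as $R\to\infty$, uniformly in $g$. It remains to prove
$$\lim_{R\to\infty}\limsup_{g\to\infty}\mathbb E(F_R-F)=0. \tag{7}$$

Fix $\ell_0$ and $s_1\in(1,t)$. Choose $\theta$ small and $D$ large, so that the number $s$ of Proposition 5 converges to a limit greater than $s_1$. Take $R\ge D+1$, and suppose that $X\in\mathcal X_g$ and that the event in (W3) holds.

We claim that, for large $g$, every $\alpha\in\mathcal S(X)\setminus\mathcal S_R$ contains a $D$-separated arc of length $m_0=(R-D)/2$.

By (G3), a point moved at most $R$ by some nontrivial element of $\Gamma$ lies within a distance $w=w(R,\ell_0)$ of a lift of a member of $\mathcal S_R$. For large $g$, the closed $w$-neighbourhoods of these lifts form a disjoint, locally finite family. A complete geodesic contained in their union lies in one of them, and so equals its central line.

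A lift of $\alpha$ therefore contains a point $z$ with $d(z,Az)>R$ for all $A\neq1$. Distinct lifts of the arc of length $m_0$ starting at $z$ are at distance at least $R-2m_0=D$. This proves the claim.

Proposition 5 now gives
$$F_R-F\le o(1)+C\sum_{\beta\in\mathcal S(X)}\ell(\beta)e^{-\ell(\beta)}\,e^{-(s_1-1)\max(m_0,\,\ell(\beta))},$$
with $C$ independent of $R$. Since $e^{-x}\sinh^2(x/2)\le\frac14$, (W4) yields
$$\limsup_{g\to\infty}\mathbb E\bigl[(F_R-F)\mathbf 1_{\mathcal X_g}\bigr]\le C\int_0^\infty e^{-(s_1-1)\max(m_0,x)}\,dx .$$
The right side tends to $0$ as $R\to\infty$. Letting $\ell_0\to0$ proves (7).

Steps 1–3 show that $F-Q\to0$ in probability and that $F\to Z(t)$ in distribution. Since $0\le F\le1$, the expectations converge as well. ∎
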